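\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\Dm}{\mathbb D}
\newcommand{\calP}{\mathcal P}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\calE}{\mathcal E}
\newcommand{\calD}{\mathcal D}
\newcommand{\calA}{\mathcal A}
\newcommand{\calS}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{{\mathrm{HS}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

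\title[Screening of the Caflisch-Luke divergence]{Dynamical screening of the Caflisch-Luke divergence by a stable stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider spheres that settle in a Stokes fluid, in a column of width $L$, from independent random positions. The variance of their initial velocities is of order $L$. This divergence, found by Caflisch and Luke, does not persist in experiments, and physicists have proposed that it is damped by a very small stable concentration gradient $\beta$. We prove that this mechanism operates in the deterministic many-particle dynamics, with Rotne-Prager-Yamakawa interactions and at fixed volume fraction. For $L^{-5/2}\ll\beta\le L^{-3/2}$ and for times $(\beta L^2)^{-1}\ll t\ll\beta^{-1/5}$ (up to logarithms), the settling velocity of a tagged particle is asymptotically Gaussian, with an explicit variance of order $(\beta t)^{-1/2}$ that does not depend on $L$. Over the same times, long-wave density fluctuations are suppressed. The analysis reaches both the critical stratification $L^{-5/2}$ and the velocity scale $\beta^{-1/5}$ predicted in the physics literature.
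\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Caflisch-Luke paradox and its dynamical version}

In a well-stirred suspension of heavy spheres, a region of size $L$ typically holds $L^{3/2}$ particles more or fewer than average. Since its viscous drag is of order $L$, it sinks or rises at a speed of order $L^{1/2}$. The variance of the settling velocity should thus grow linearly with the size of the container, as computed by Caflisch and Luke \cite{CL}. In experiments, such large swirls are seen right after stirring, but they die out and leave much smaller fluctuations, cf.~\cite{GH}.

The mathematical study of this paradox has so far been static: one prescribes the law of the positions and studies the instantaneous velocities. Gloria \cite{G} established the Caflisch-Luke upper bounds for a scalar model, and pointed out that the absence of the divergence in experiments was still unexplained. Duerinckx and Gloria extended these bounds to rigid spheres in a Stokes fluid \cite{DG22}, and recently justified Batchelor's formula for the mean settling speed \cite{DG26}. They also proved in \cite{DG22}, in line with Koch and Shaqfeh \cite{KS}, that the variance stays bounded if the positions are \emph{assumed} to be hyperuniform in a suitable sense. This leaves open whether the \emph{motion} of the particles can remove the divergence from well-stirred data, which is the subject of this article.

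\medskip

We work in the laterally periodic column $\Dm=(\R/L\Z)^2\times\R$, with points $x=(x',z)$ and wave vectors $k=(k',k_3)$. The viscosity, the radius of the spheres, and their buoyant weight are set to $1$. Like Caflisch and Luke, we add up the flows generated by the individual particles. We use the standard Rotne-Prager-Yamakawa mobility \cite{RP,Y}, that is, the Stokeslet averaged over the surfaces of both spheres. In the frame that falls with an isolated sphere, the centers $x_i=(x_i',z_i)$ solve
\begin{equation}\label{e.dyn}
\dot x_i=\sum_{j\ne i}K(x_i-x_j),\qquad \hat K(k)=\sigma(k)\,\frac{(k_3k',-|k'|^2)}{|k|^4},\qquad \sigma(k)=\frac{\sin^2|k|}{|k|^2}.
\end{equation}
The kernel $K$ is even, Lipschitz, divergence-free, and has zero horizontal averages. It behaves like $|x|^{-1}$ for $1\ll|x|\ll L$. Its vertical component is $K_3=-g$, where
\begin{equation}\label{e.Gamma}
\hat g(k)=\Gamma(k):=\sigma(k)\frac{|k'|^2}{|k|^4}.
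\end{equation}

The flow of \eqref{e.dyn} preserves volume. In a fully periodic box, a homogeneous Poisson process is therefore invariant and the divergence persists forever. Luke \cite{L} observed on a linearized continuum model that the situation changes if the concentration decreases with height. Tee, Mucha, and their collaborators \cite{T02,M04,T07} then argued, by scaling arguments, simulations, and experiments, that any gradient $\beta\gg L^{-5/2}$ is enough, and that it brings the fluctuations down from $L^{1/2}$ to $\beta^{-1/5}$. We address the following questions for the particle system \eqref{e.dyn}:
\begin{itemize}
\item[(I)] Does a stable stratification reduce the fluctuations to a size independent of $L$?
\item[(II)] Does this hold down to $\beta\sim L^{-5/2}$, and until the scale $\beta^{-1/5}$ is reached?
\item[(III)] What are the laws of the settling velocity and of the density during the decay?
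\end{itemize}

\medskip

Notation:
\begin{itemize}
\item We set $\gamma:=|\log\beta|$ and $\langle x\rangle:=(1+|x|^2)^{1/2}$, and $\nabla'$ is the horizontal gradient. A Fourier multiplier and its symbol are denoted by the same letter. Functions on $\Dm$ are identified with periodic functions on $\R^3$.
\item We write $\lesssim$ for an inequality up to a constant $C$ that depends only on the profile $\bar n$ and on the exponent $\delta$ below (and on auxiliary parameters that are kept fixed), and $\sim$ for a two-sided inequality. Throughout, $\beta$ is small enough.
\end{itemize}

\subsection{Stratified initial data and main results}

\begin{defin}[Stably stratified suspension]\label{def:data}
Fix a smooth bounded function $\bar n:\R\to(0,\infty)$ such that $\bar w:=-\bar n'/\bar n$ is positive, bounded, and satisfies $|\bar w^{(j)}|\le C_j\bar w$ for all $j$. For $\beta>0$, the initial configuration $\calP_0=\{x_i(0)\}_i$ is the Poisson point process on $\Dm$ with intensity
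$$
n(z):=\frac{\bar n(\beta z)}{\cosh(\beta^{10}z)},
$$
and $\calP_t=\{x_i(t)\}_i$ is its evolution under \eqref{e.dyn}. We observe the suspension in the region $\calO:=\{|z|\le\beta^{-1}\}$, and set $I_t:=\{i:x_i(t)\in\calO\}$.
\end{defin}

A typical profile is the diffuse front $\bar n(s)=n_0(1+e^s)^{-1}$, with any $n_0>0$. In $\calO$ we have $n\sim1$ and $-n'\sim\beta$. The hyperbolic cosine is a remote cut-off, the only role of which is to make the number of particles finite.

We consider time horizons $T$ such that, for some fixed $\delta>0$,
\begin{equation}\label{e.hyp}
\beta TL^2\ge1\qquad\text{and}\qquad(\beta^{\frac32}T^{\frac12}+\beta^2T^3)L^2\le\beta^\delta.
\end{equation}
If $L^{-5/2}\le\beta\le L^{-3/2}$, this holds with $\delta=\frac1{16}$ in the whole range $(\beta L^2)^{-1}\le T\le\beta^{-1/5}$. Finally, the linear theory (cf.~Section~\ref{sec:heur}) predicts for the $i$-th particle the vertical velocity
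\begin{equation}\label{e.pred}
\bar v_i(t):=-\sum_{j\ne i}G_{t|n'(z_i(0))|}\big(x_i(0)-x_j(0)\big),\qquad\hat G_s:=\Gamma e^{-s\Gamma}.
\end{equation}
This is an explicit function of the initial data, and $\bar v_i(0)=\dot z_i(0)$ has variance of order $L$.

\medskip

Our main result bounds the true velocities and shows that they follow this prediction.

\begin{theor}\label{th:main}
Assume \eqref{e.hyp}. Then
\begin{equation}\label{e.main1}
\fint_0^T\E\Big[\frac1{|\calO|}\sum_{i\in I_t}|\dot z_i(t)|\Big]dt\,\lesssim\,(\beta T)^{-\frac14}+T\gamma^4.
\end{equation}
If in addition $\beta T^5\gamma^{16}\le1$, then
\begin{equation}\label{e.main2}
\fint_0^T\E\Big[\frac1{|\calO|}\sum_{i\in I_0\cap I_t}|\dot z_i(t)-\bar v_i(t)|\Big]dt\,\lesssim\,(\beta T)^{-\frac14}\Big((\beta T^5\gamma^{16})^{\frac1{52}}+\beta^{\frac\delta{24}}\Big).
\end{equation}
\end{theor}

The rate $(\beta T)^{-1/4}$ is sharp, as the next result shows. By a \emph{tagged particle} we mean a typical element of $I_0$: the expectation of a quantity $\Phi_i$ attached to it is $\E[\sum_{i\in I_0}\Phi_i]/\E[\sharp I_0]$. We write $n_i:=n(z_i(0))$ and $\ell_i:=(T|n'(z_i(0))|)^{-1/2}$.

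\begin{cor}\label{cor:clt}
Let $\beta\downarrow0$ in such a way that \eqref{e.hyp} holds, $\beta TL^2\to\infty$, and $\beta T^5\gamma^{16}\to0$. Let $i$ be a tagged particle.
\begin{enumerate}[(i)]
\item The process $s\mapsto(n_i\ell_i)^{-1/2}\dot z_i(sT)$ converges in law in $L^1(0,1)$ to the centered Gaussian process with covariance
$$
(s,s')\mapsto\frac3{64\sqrt{\pi(s+s')}}.
$$
\item For all real-valued $\varphi$ with $\hat\varphi\in C_c^\infty(\R^3\setminus\{0\})$, the random variable
$$
(n_i\ell_i^3)^{-\frac12}\sum_j\varphi\Big(\frac{x_i(T)-x_j(T)}{\ell_i}\Big),
$$
where the sum includes periodic images, converges in law to a centered Gaussian with variance $(2\pi)^{-3}\int_{\R^3}|\hat\varphi(k)|^2\exp(-2|k'|^2/|k|^4)\,dk$.
\end{enumerate}
\end{cor}

On a shorter time interval we also control the second moment of all three components of the velocity field $u(t,x):=\sum_jK(x-x_j(t))$.

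\begin{prop}\label{prop:var}
Assume \eqref{e.hyp} and $\beta T^4L^2\gamma^3\le1$. Then
$$
\fint_0^T\fint_\calO\E\big[|u(t,x)|^2\big]\,dx\,dt\,\lesssim\,(\beta T)^{-\frac12}.
$$
\end{prop}

These results answer (I)--(III). For $L^{-5/2}\le\beta\le L^{-3/2}$, and with no smallness condition on the density:
\begin{itemize}
\item for $(\beta L^2)^{-1}\ll t\ll\beta^{-1/5}\gamma^{-16/5}$, the settling velocity is asymptotically Gaussian with variance $\frac3{64}\,n\,(2\pi|n'|t)^{-1/2}$, from which $L$ has disappeared;
\item for $T=\beta^{-1/5}$, its mean size is at most $C\beta^{-1/5}\gamma^4$, which is much smaller than $L^{1/2}$ as soon as $\beta\gg L^{-5/2}(\log L)^{20}$;
\item at the scale $(\beta t)^{-1/2}$, the dynamics turns the flat structure factor of the Poisson process into $\exp(-2t|n'||k'|^2/|k|^4)$, which vanishes as $k\to0$ in every non-vertical direction.
\end{itemize}

Let us be explicit about what is not proved. The model \eqref{e.dyn} is pairwise: it ignores volume exclusion and the multibody corrections that are kept in the static works \cite{G,DG22,DG26}. In the full time range we control the vertical velocity in $L^1$ and in law, whereas second moments and horizontal components are only treated in the range of Proposition~\ref{prop:var} (which yields for instance the bound $L^{13/16}\log L$ when $\beta=L^{-3/2}$). We do not prove that the fluctuations stay of order $\beta^{-1/5}$ for $t\gg\beta^{-1/5}$, nor that screening fails for $\beta\ll L^{-5/2}$. Finally, stratification is only one of the mechanisms invoked for actual experiments, cf.~\cite{GH}.

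\subsection{Theorem~\ref{th:main}, linear damping, and Liouville's theorem}\label{sec:heur}

The density fluctuation $\rho=\sum_i\delta_{x_i}-n$ formally solves
$$
\partial_t\rho+u\cdot\nabla\rho=-n'u_3=-|n'|\,\Gamma\rho.
$$
If one drops the transport term and freezes $n'$, the mode $k$ is damped at rate $|n'|\Gamma(k)$. This is Luke's mechanism, and it leads to \eqref{e.pred}. At time $t$, the largest surviving eddies have size $\ell=(\beta t)^{-1/2}$ and velocity $\ell^{1/2}$. Their turnover time is $\ell^{1/2}$ as well, so that the linearization can only be expected to hold for $t\ll\ell^{1/2}$, that is, for $t\ll\beta^{-1/5}$. Up to a logarithm, \eqref{e.main2} covers this entire range.

The difficulty is that $\beta^{-1/5}$ is a power of the number of particles, while the relative motion of neighbouring particles is already nonlinear at times of order one. One cannot hope to compare microscopic trajectories by a Gr\"onwall argument. For comparison, the mean-field limits of \cite{H,M} concern the macroscopic density over a bounded number of mean-field times, and the mean-field time is here $(\beta L^2)^{-1}$. Linearized dynamics of fluctuations for singular interactions were recently derived in \cite{DJ} near a Gibbs equilibrium. The stability of stratified states is known for the two-dimensional Stokes-transport equation \cite{DGL} under small smooth perturbations, whereas our data are at the level of white noise. To our knowledge, no screening mechanism for the Caflisch-Luke divergence had been derived from a particle dynamics.

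Our proof has two parts. The first one rests on Liouville's theorem, which expresses the law of $\calP_t$ as the initial law tilted by $e^{-A_t}$. Such identities are classical in non-equilibrium statistical mechanics \cite{ES}. Here $\dot A_t$ turns out to be a weighted viscous dissipation with the self-energies removed, and a stable stratification makes the weight positive. A bootstrap then shows that $A_t$ is at most of the order of the number of cells of size $\ell$, which is much smaller than the number of particles in a single cell. As in the entropy method for hydrodynamic limits \cite{GPV}, this transfers large deviation bounds from the Poisson process to all times $t\le T$, and it yields sharp a priori estimates on all scales below $\ell$.

These estimates are only averaged in space and time, and they do not exclude rare intense eddies. In the second part we treat the scales between $\ell$ and $L$ by an $L^1$ theory in the frame of each particle. It combines a commutator estimate as in \cite{DL} with a truncation in the spirit of equations with $L^1$ data \cite{BG}, at a level tuned to each scale.

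\bigskip

Section~\ref{sec:structure} lists the intermediate statements. The main results and the large-scale estimate are proved in Section~\ref{sec:main}, the a priori estimates in Section~\ref{sec:apriori}, and the two remaining lemmas in Section~\ref{sec:aux}.

\tableofcontents

\section{Structure of the proofs}\label{sec:structure}

From now on we assume \eqref{e.hyp}, and we measure lengths in units of $\ell:=(\beta T)^{-1/2}$, times in units of $T$, and velocities in units of $\ell^{1/2}$. Set
$$
a:=\frac1\ell,\quad N:=\ell^3,\quad\Lambda:=\frac L\ell,\quad H:=\frac1{\beta\ell},\quad V:=\Lambda^2H,\quad\e:=\frac T{\sqrt\ell}=\frac H{\sqrt N}=(\beta T^5)^{\frac14}.
$$
With $\alpha:=\beta^\delta$, assumption \eqref{e.hyp} reads
\begin{equation}\label{e.hyp2}
\Lambda\ge1,\qquad(1+\e^2)\frac{\Lambda^2}H\le\alpha,\qquad\text{and it implies}\qquad\alpha^{-1}\le V\le\alpha N.
\end{equation}
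In particular $1\le\ell,\Lambda,H,L\le\beta^{-1}$ and $a\to0$. We keep the same letters for the rescaled objects. The column $\Dm$ now has period $\Lambda$, the factor $\sigma(k)$ in $\hat K$ and $\Gamma$ becomes $\sigma(ak)$, the law $\pi$ of $\calP_0$ is Poisson with intensity $Nn$, and
$$
\dot x_i=\e v_i,\qquad v_i:=N^{-\frac12}\sum_{j\ne i}K(x_i-x_j),\qquad0\le t\le1.
$$
We write $\calZ_c:=\{|z|\le cH\}$, so that $\calO=\calZ_1$, and
$$
b:=-Hn'=(w+w_\infty)n,\qquad w(z):=\bar w(\tfrac zH),\qquad|w_\infty|\le\beta^9.
$$
We have $|b|+H|b'|\lesssim1$ and $\int_\Dm wn\lesssim V$, while $b\sim w\sim n\sim1$ on $\calZ_c$ for each fixed $c$.

\medskip

Fix a smooth radial function $\chi$ with $\mathds1_{|k|\le1}\le\chi\le\mathds1_{|k|\le2}$, and define the multipliers $S_R:=\chi(Rk)$ and $P_R:=S_R-S_{2R}$. The letter $R$ always stands for a dyadic number with $1\le R\le\Lambda$. We set
$$
\rho:=N^{-\frac12}\sum_i\delta_{x_i}-N^{\frac12}n,\qquad u:=K*\rho,\qquad U:=S_1u=\sum_RP_Ru,\qquad v_i^\sharp:=v_i-U(x_i).
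$$
Here we used that $u$ has no mode with $k'=0$, hence none with $|k|<2\pi/\Lambda$. For the same reason $K*n=0$. Since $\nabla\cdot u=0$, the equations of motion take the exact form
\begin{equation}\label{e.rho}
\partial_t\rho+\e\nabla\cdot(U\rho+J)=bu_3=-b\,\Gamma\rho,\qquad J:=N^{-\frac12}\sum_iv_i^\sharp\delta_{x_i}-N^{\frac12}n(u-U).
\end{equation}

The number $\sharp\calP$ of particles is conserved, and it is a Poisson variable with mean $\lesssim\beta^{-12}$. All the quantities estimated below are bounded by $\beta^{-C}(1+\sharp\calP)^C$. Let $m$ denote an exponent that can be taken as large as we please. Two types of terms are then smaller than any power of $\beta$ in every $L^p(\Pm)$: contributions of events of probability $O(\beta^m)$, and contributions from vertical distances $\gtrsim\gamma^{-2}H$ in convolutions with kernels that decay like $\langle z/\Lambda\rangle^{-m}$. We call such terms and events \emph{negligible}, and we omit them from the estimates.

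\medskip

We start with the properties of the kernels. Fix $p_1,p_2\in C_c^\infty(\R^3\setminus\{0\};[0,1])$, radial, with $p_1=1$ on the support of $P_1$ and $p_2=1$ on the support of $p_1$. Define
$$
\Gamma_R:=p_2(Rk)\Gamma,\qquad\hat\psi_\tau:=p_1(Rk)\,\Gamma e^{-\tau\Gamma},\qquad R_\tau:=R(1+\tau R^2)^{\frac12},
$$
where $\psi_\tau$ is viewed as a function on $\R^3$. Note that $\partial_\tau\psi_\tau=-\Gamma_R\psi_\tau$.

\begin{lem}\label{lem:kernel}
\begin{enumerate}[(i)]
\item On $\Dm$ we have $|S_1K|\lesssim1$, and $|(1-S_s)K(x)|\lesssim(a+|x|)^{-1}\langle x/s\rangle^{-m}$ for $a\le s\le1$. There is a universal $r_0\in(0,\frac12)$ such that $g(x)\sim(a+|x|)^{-1}$ for $|x|\le r_0$.
\item For $s>0$,
\begin{gather*}
\|G_s\|^2_{L^2(\Dm)}\lesssim\Lambda\wedge s^{-\frac12},\qquad\|zG_s\|_{L^2(\Dm)}^2\lesssim\Lambda^3,\qquad\|G_s\|_{L^\infty}\lesssim a^{-1},\\
\|(1-S_1)G_s\|_{L^2(\Dm)}+\|S_1G_s\|_{L^\infty}\lesssim1.
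\end{gather*}
\item For $\tau\ge0$,
$$
|\psi_\tau|+R_\tau|\nabla'\psi_\tau|+R|\partial_z\psi_\tau|\lesssim\frac{\omega_\tau}{R^{-2}+\tau},\qquad\omega_\tau(x):=\frac1{R_\tau^2R}\Big\langle\Big(\frac{x'}{R_\tau},\frac zR\Big)\Big\rangle^{-m}.
$$
\end{enumerate}
\end{lem}

With $b_i:=b(z_i(0))$, the prediction \eqref{e.pred} and its large-scale part become
$$
\bar v_i(t)=-N^{-\frac12}\sum_{j\ne i}G_{b_it}(x_i(0)-x_j(0)),\qquad\bar U_i(t):=-\big(S_1G_{b_it}*\rho(0)\big)(x_i(0)).
$$
Since $G_s$ has zero horizontal averages, the Mecke formula \cite{LP} and Lemma~\ref{lem:kernel}(ii) give for $0<t\le1$
\begin{equation}\label{e.lin}
\frac1{NV}\E\Big[\sum_{x_i(0)\in\calZ_c}\Big(t^{\frac12}|\bar U_i(t)|^2+|\bar v_i(t)-\bar U_i(t)|^2\Big)\Big]\lesssim1.
\end{equation}

The probabilistic input consists of two tail bounds for the quadratic forms
$$
F[\kappa]:=\iint_{x\ne y}\kappa\,d\rho\,d\rho=\frac1N\sum_{i\ne j}\kappa(x_i,x_j)-\sum_i\int\big(\kappa(x_i,\cdot)+\kappa(\cdot,x_i)\big)n+N\iint\kappa\,n\otimes n,
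$$
which only depend on the symmetric part of $\kappa$. We write $\|\kappa\|_\HS^2:=\iint\kappa^2\,n\otimes n$, we denote by $\|\kappa\|_\op$ the operator norm on $L^2(\Dm)$, and we set $\|\kappa\|_{\infty,2}:=\sup_x(\|\kappa(x,\cdot)\|_{L^2}+\|\kappa(\cdot,x)\|_{L^2})$.

\begin{lem}\label{lem:tail}
Let $\kappa$ be bounded and let $y>0$.
\begin{enumerate}[(i)]
\item Outside a set of $\pi$-measure $\lesssim e^{-y}$,
$$
|F[\kappa]|\lesssim\|\kappa\|_\HS\,y^{\frac12}+\Big(\|\kappa\|_\op+\|\kappa\|_{\infty,2}\big(\tfrac yN\big)^{\frac12}+\|\kappa\|_{L^\infty}\tfrac yN\Big)y.
$$
\item If $\kappa$ is symmetric and nonnegative, and if $\sup_x\int\kappa(x,\cdot)n\le B$, then outside a set of $\pi$-measure $\le e^{-y}$,
$$
F[\kappa]\ge-8By-8B^{-1}\|\kappa\|_\HS^2.
$$
\end{enumerate}
\end{lem}

Part (i) is known \cite{GLZ,HRB,AK}. Part (ii) is a one-sided relative of the large deviation estimate of Jabin and Wang \cite{JW}. It does not involve $\|\kappa\|_{L^\infty}$, and this is what allows us to handle the singularity of the Stokeslet. We apply these bounds to the renormalized dissipation
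$$
D:=\frac1N\sum_{i\ne j}(w+w_\infty)(z_i)\,g(x_i-x_j)=F\big[(w+w_\infty)(x)g(x-y)\big].
$$
For $0<r\le r_0$, set $\calA:=-\triangle(1-r^2\triangle)$, and
$$
\kappa_+(x,y):=\tfrac12(w(x)+w(y))\,g(x-y)\mathds1_{|x-y|\le r},\qquad Z:=\calA^{-1}\nabla'\rho,
$$
$$
\calD:=\max\{F[\kappa_+],0\}+\frac12\int_\Dm w|Z|^2.
$$

\begin{lem}\label{lem:diss}
There exist $r\in(0,r_0]$ and $\lambda\ge1$, depending only on $\bar n$, such that $D\ge\calD-\frac12\lambda V$ outside a set of $\pi$-measure $\lesssim e^{-2\lambda V}$.
\end{lem}

We fix these values of $r$ and $\lambda$, and we call a set $\calE$ of configurations \emph{rare} if $\pi(\calE)\lesssim e^{-2\lambda V}$. Liouville's theorem upgrades Lemma~\ref{lem:diss} to the following dynamical statement.

\begin{prop}\label{prop:transfer}
If $\calE$ is rare, then the event $\{\calP_t\in\calE\}$ is negligible, uniformly in $t\in[0,1]$. Moreover, $\int_0^1\calD(\calP_t)\,dt\lesssim V$ outside a negligible event.
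\end{prop}

It entails the a priori estimates on which the rest of the argument is based.

\begin{cor}\label{cor:apriori}
Fix $c\ge1$. Up to negligible terms, the following holds at each time $t\in[0,1]$.
\begin{enumerate}[(i)]
\item Tile $\Dm$ by congruent boxes with sides in $[\frac12,1]$. Each box contains at most $CN$ particles, and each box that meets $\calZ_c$ contains at least $N/C$ particles.
\item For $a\le s\le1$ and $\phi_s=s^{-3}\phi(\cdot/s)$, with $\phi$ in a bounded subset of the Schwartz class, $\int_{\calZ_c}|\phi_s*\rho|^2\lesssim s^{-3}V$.
\item $\int_{\calZ_c}|u-U|^2+\frac1N\sum_{x_i\in\calZ_c}|v_i^\sharp|\lesssim V$.
\end{enumerate}
In addition, for all $R$,
\begin{equation}\label{e.apriori}
\int_0^1\int_{\calZ_c}\Big(|\nabla U|^2+\Lambda^{-2}|U|^2+R^4|\nabla'P_R\rho|^2+|S_{1/2}J|\Big)\lesssim V.
\end{equation}
\end{cor}

By (i), sums over particles are controlled by integrals. Indeed, the weights $\omega=\omega_\tau$ and $\omega=\langle\cdot\rangle^{-m}$ vary by a bounded factor on each box, so that for $p=1,2$
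\begin{equation}\label{e.sample}
\frac1N\sum_{x_i\in\calZ_c}(\omega*|h|)^p(x_i)\lesssim\int_{\calZ_{c+\gamma^{-2}}}|h|^p.
\end{equation}
If $h$ has its spectrum in a fixed ball, as is the case for $U$ and $\nabla U$, this applies to point values through the bound
\begin{equation}\label{e.band}
\sup_{|y-x|\le2}|h(y)|\lesssim(\langle\cdot\rangle^{-m}*|h|)(x).
\end{equation}
Next, few particles travel far. Let $d_i:=\sup_{t\le1}|z_i(t)-z_i(0)|$, and call the $i$-th particle \emph{slow} if $d_i\le\gamma^{-2}H$.

\begin{lem}\label{lem:slow}
Let $\mathcal I$ be the set of particles that visit $\calZ_4$ during $[0,1]$. Then
\begin{gather}
\frac1{NV}\E\Big[\sum_{i\in\mathcal I}(d_i\wedge H)^2\Big]\lesssim\alpha\frac{H^2}{\Lambda^2},\label{e.disp}\\
\frac1{NV}\E\Big[\sum_{i\in\mathcal I\text{ not slow}}\int_0^1\Big(|U(t,x_i(t))|\mathds1_{x_i(t)\in\calZ_4}+|\bar U_i(t)|\mathds1_{x_i(0)\in\calZ_4}\Big)dt\Big]\lesssim\gamma^2\sqrt\alpha.\label{e.fast}
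\end{gather}
\end{lem}

Estimate \eqref{e.apriori} only gives $|U|\lesssim\Lambda$ on average, which is worse than the Caflisch-Luke size $\Lambda^{1/2}$. The key result removes the dependence on $\Lambda$. We use the notation
$$
\|h\|_{p,c}:=\Big(\frac1V\E\Big[\int_0^1\int_{\calZ_c}|h|^p\Big]\Big)^{\frac1p},
$$
and we drop the index $c$ in estimates that hold for every fixed $c$.

\begin{prop}\label{prop:key}
We have $\|U_3\|_{1,2}\lesssim1+\e\gamma^4$. If $\e\gamma^4\le1$, then
\begin{equation}\label{e.key}
\frac1{NV}\E\Big[\int_0^1\sum_{i\in I_0\cap I_t}|U_3(t,x_i(t))-\bar U_i(t)|\,dt\Big]\lesssim\gamma^2(\sqrt\e+\sqrt\alpha).
\end{equation}
\end{prop}

\section{Proofs of the main results}\label{sec:main}

\subsection{Theorem~\ref{th:main}: Decay of the settling velocities}

In the original units we have $|\calO|=2NV$ and $\dot z_i=\ell^{1/2}(U_3(x_i)+v_{i,3}^\sharp)$.

\step1 Proof of \eqref{e.main1}.

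By Corollary~\ref{cor:apriori}(iii), \eqref{e.sample}, \eqref{e.band}, and Proposition~\ref{prop:key}, the left-hand side of \eqref{e.main1} is $\lesssim\ell^{1/2}(1+\e\gamma^4)=(\beta T)^{-1/4}+T\gamma^4$.

\step2 Proof of \eqref{e.main2}.

To make the contribution of $v_i^\sharp$ small, we cut at a scale below $\ell$. This amounts to using the results of Section~\ref{sec:structure} with the longer horizon
$$
T':=T/\eta,\qquad\eta:=\max\{(\e\gamma^4)^{\frac4{13}},\beta^{\frac\delta6}\}\le1.
$$
It satisfies \eqref{e.hyp} with $\delta/2$ in place of $\delta$, and its parameters are $\ell'=\eta^{1/2}\ell$ and $\e'=\eta^{-5/4}\e$. In particular $\gamma^2\sqrt{\e'}\le\eta$ and $\gamma^2\beta^{\delta/4}\lesssim\eta$. In the units associated with $T'$, we average over $t\in[0,\eta]$ the inequality
$$
|v_{i,3}-\bar v_i|\le|v_i^\sharp|+|\bar v_i-\bar U_i|+|U_3(x_i)-\bar U_i|.
$$
The first two terms contribute $O(1)$ by Corollary~\ref{cor:apriori}(iii) and \eqref{e.lin}, which hold at each time. By \eqref{e.key}, the last one contributes $\lesssim\eta^{-1}\gamma^2(\sqrt{\e'}+\beta^{\delta/4})\lesssim1$. The left-hand side of \eqref{e.main2} is thus $\lesssim\sqrt{\ell'}=\eta^{1/4}(\beta T)^{-1/4}$, as claimed. \qed

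\subsection{Proposition~\ref{prop:key}: Damping of the large scales}\label{sec:key}

The argument has four steps. We derive a transport equation for each dyadic block of $\rho$, truncate it, solve it along the particles, and buckle. In the first three steps $R$ is fixed and $f:=P_R\rho$, so that $P_Ru_3=-\Gamma_Rf=-\psi_0*f$. With $\rho^\flat:=S_{1/4}\rho$, Corollary~\ref{cor:apriori} gives
\begin{equation}\label{e.budget}
\|\rho^\flat\|_2+\|f\|_2+R^2\|\nabla'f\|_2+\|\nabla U\|_2+\Lambda^{-1}\|u\|_2+\|S_{1/2}J\|_1\lesssim1.
\end{equation}

\step1 Equation for $f$:
\begin{equation}\label{e.f}
\partial_tf+\e U\cdot\nabla f+b\,\Gamma_Rf=e,\qquad\|e\|_1\lesssim\e+\alpha.
\end{equation}
By \eqref{e.rho}, this equation holds with
$$
e=\e\big(U\cdot\nabla f-P_R\nabla\cdot(U\rho)\big)-\e P_R\nabla\cdot S_{1/2}J+[P_R,b]u_3.
$$
If $\phi_R$ denotes the kernel of $P_R$, the first term equals
$$
\e\int_{\R^3}\nabla\phi_R(x-y)\cdot(U(x)-U(y))\,\rho^\flat(y)\,dy.
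$$
We could replace $\rho$ by $\rho^\flat$ because the function it is tested against has spectrum in $\{|k|\le4\}$. Since the $L^2$ norm of $U-U(\cdot-h)$ is controlled by $|h|$ times that of $\nabla U$, and $\int|h||\nabla\phi_R(h)|dh\lesssim1$, this term has norm $\lesssim\e\|\nabla U\|_2\|\rho^\flat\|_2\lesssim\e$. The second term has norm $\lesssim\e/R$, and the third one $\lesssim\frac RH\|u\|_1\lesssim\frac{\Lambda^2}H\le\alpha$.

\step2 Truncation.

Let $\theta>0$ be chosen later, and set $M:=R/\theta$ and $q:=\max\{-M,\min\{f,M\}\}$. We claim that
\begin{equation}\label{e.q}
\partial_tq+\e U\cdot\nabla q+b\,\Gamma_Rq=\tilde e,\qquad\|\tilde e\|_1\lesssim\theta+\e+\alpha,\qquad\|\Gamma_Rq\|_2\lesssim R.
\end{equation}
By the chain rule,
$$
\tilde e=\mathds1_{|f|<M}\,e+\mathds1_{|f|\ge M}\,b\,\Gamma_Rf-b\,\Gamma_R(f-q).
$$
The symbol $\Gamma$ contains a factor $k'$. Hence both $\Gamma_Rh$ and $\psi_0*h$ are of the form
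\begin{equation}\label{e.factor}
R^3\,\Phi_R*\nabla'h,\qquad\Phi_R=R^{-3}\Phi(\cdot/R),
\end{equation}
with a vector field $\Phi$ bounded in the Schwartz class. As $|\nabla'q|\le|\nabla'f|$, this and \eqref{e.budget} give $\|\Gamma_Rf\|_2+\|\Gamma_Rq\|_2\lesssim R$. Moreover $\nabla'(f-q)=\mathds1_{|f|\ge M}\nabla'f$ and $\mathds1_{|f|\ge M}\le|f|/M$, so that
\begin{equation}\label{e.trunc}
\|\mathds1_{|f|\ge M}\Gamma_Rf\|_1+R^3\|\nabla'(f-q)\|_1\lesssim\frac RM=\theta.
\end{equation}
This proves \eqref{e.q}.

\step3 Duhamel's formula along a particle.

Let $\calS_c$ be the set of slow particles that start in $\calZ_c$. Set $\iota:=2\gamma^{-2}$, and
$$
X(c):=\|U_3\|_{1,c},\qquad Y(c):=\frac1{NV}\E\Big[\int_0^1\sum_{i\in\calS_c}|U_3(t,x_i(t))-\bar U_i(t)|\,dt\Big].
$$
We claim that for $1\le c\le4$
\begin{equation}\label{e.Y}
Y(c)\lesssim\gamma^2\Big(\theta+\e+\sqrt\alpha+\frac\e\theta\big(1+X(c+\iota)\big)\Big).
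\end{equation}
Fix $i\in\calS_c$ and $t\le1$, and differentiate $s\mapsto(\psi_{b_i(t-s)}*q(s))(x_i(s))$. Using \eqref{e.q}, $\partial_\tau\psi_\tau=-\Gamma_R\psi_\tau$, and $\nabla\cdot U=0$, we obtain
\begin{multline}\label{e.duhamel}
(\psi_0*q(t))(x_i(t))-(\psi_{b_it}*q(0))(x_i(0))\\
=\int_0^t\Big(\psi*\big(\tilde e+(b_i-b)\Gamma_Rq\big)(x_i)+\e\int_{\R^3}\nabla\psi(x_i-y)\cdot(v_i-U(y))\,q(y)\,dy\Big)ds,
\end{multline}
where $\psi=\psi_{b_i(t-s)}$ and all the other quantities are taken at time $s$. In the last term we write $v_i=U(x_i)+v_i^\sharp$. We use $|q|\le|f|$ for the horizontal components of $U(x_i)-U(y)$, and $|q|\le M$ for the rest. Set $\tau:=t-s$ and recall that $b_i\sim1$. By Lemma~\ref{lem:kernel}(iii), the integrand is $\lesssim(R^{-2}+\tau)^{-1}(E_i^1+E_i^2+E_i^3+E_i^4)$, with
\begin{align*}
E_i^1&:=(\omega_\tau*|\tilde e|)(x_i),\\
E_i^2&:=H^{-1}(d_i+R)\,(\omega_\tau*|\Gamma_Rq|)(x_i),\\
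E_i^3&:=\e R_\tau^{-1}\int_{\R^3}\omega_\tau(x_i-y)\,|U(x_i)-U(y)|\,|f(y)|\,dy,\\
E_i^4&:=\tfrac\e\theta\big(|v_i^\sharp|+|U_3(x_i)|+(\omega_\tau*|U_3|)(x_i)\big).
\end{align*}
We sum over $i\in\calS_c$ at fixed $s$ by means of \eqref{e.sample}, noting that these particles stay in $\calZ_{c+\gamma^{-2}}$. The resulting bounds do not depend on $\tau$, so that the integral over $t$ only costs the factor $\int_0^1(R^{-2}+\tau)^{-1}d\tau\lesssim\gamma$. After taking expectations, integrating in $s$, and dividing by $NV$, the four terms contribute $\gamma$ times the following.
\begin{itemize}
\item For $E^1$, we get $\|\tilde e\|_1\lesssim\theta+\e+\alpha$.
\item For $E^2$, the Cauchy-Schwarz inequality and \eqref{e.disp} give $H^{-1}(\sqrt\alpha H/\Lambda+R)R\lesssim\sqrt\alpha$.
\item For $E^3$, we replace $x_i$ by an arbitrary point $x$ of its box. By \eqref{e.band}, this changes $U(x_i)$ by at most $C(\langle\cdot\rangle^{-m}*|\nabla U|)(x)$. We then argue as in Step~1, with $\int|h|\omega_\tau(h)dh\lesssim R_\tau$, and we get $\e\|\nabla U\|_2\|f\|_2\lesssim\e$.
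\item For $E^4$, Corollary~\ref{cor:apriori}(iii) and \eqref{e.band} give $\frac\e\theta(1+X(c+\iota))$.
\end{itemize}
It remains to replace $q$ by $f$ in the left-hand side of \eqref{e.duhamel}. In the first term this costs $C\theta$, by \eqref{e.factor}, \eqref{e.trunc}, and \eqref{e.sample}. In the second term it costs $C\gamma/M\le C\gamma\theta$, because $|f-q|\le f^2/M$ and $\E[f(0,x)^2]\lesssim1$. The left-hand side then becomes
$$
-P_Ru_3(t,x_i(t))-(P_RG_{b_it}*\rho(0))(x_i(0)),
$$
and its sum over the $O(\gamma)$ values of $R$ equals $\bar U_i(t)-U_3(t,x_i(t))$. This proves \eqref{e.Y}.

\step4 Buckling.

By the lower bound in Corollary~\ref{cor:apriori}(i), each box $Q$ that meets $\calZ_3$ satisfies
$$
\int_Q|U_3|\lesssim\frac1N\sum_{x_i\in Q}|U_3(x_i)|+\sup_Q|\nabla U|.
$$
We sum over the boxes that meet $\calZ_c$. The slow particles in these boxes belong to $\calS_{c+\iota}$, and the others are covered by \eqref{e.fast}. Together with \eqref{e.lin}, \eqref{e.band}, and \eqref{e.budget}, this yields $X(c)\lesssim1+Y(c+\iota)$ for $1\le c\le3$. We now take $\theta=C_0\e\gamma^2$ in \eqref{e.Y}, with $C_0$ large enough, and find
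$$
X(c)\le C(1+\e\gamma^4)+\tfrac12X(c+2\iota),\qquad1\le c\le3.
$$
Starting from $c=2$, this can be iterated $\lfloor\gamma^2/4\rfloor$ times. Since $X(4)\lesssim\Lambda\le e^\gamma$, we conclude that $X(2)\lesssim1+\e\gamma^4$.

If $\e\gamma^4\le1$, we return to \eqref{e.Y} with $\theta=\sqrt\e$ and obtain $Y(1)\lesssim\gamma^2(\sqrt\e+\sqrt\alpha)$. Combined with \eqref{e.fast}, this is \eqref{e.key}. \qed

\subsection{Corollary~\ref{cor:clt}: Gaussian limits}

Here $\Lambda\to\infty$ and $\e\gamma^4\to0$. By the Mecke formula, $x_i(0)$ has density proportional to $n\mathds1_{\calZ_1}$, and the other particles form an independent Poisson process of intensity $Nn$. By \eqref{e.disp}, the tagged particle is slow and stays in $\calZ_1$ with probability tending to one.

\step1 Proof of (i).

In the rescaled units, the process is $n_i^{-1/2}b_i^{1/4}v_{i,3}$, and by \eqref{e.main2} we may replace $v_{i,3}$ by $\bar v_i$. Given $x_i(0)=x$, the process $\bar v_i$ is a centered Poisson integral with covariance $\int(G_{b_is}G_{b_is'})(x-y)n(y)dy$. By Lemma~\ref{lem:kernel}(ii), replacing $n(y)$ by $n_i$ produces an error $\lesssim H^{-1}\Lambda^{1/2}\Lambda^{3/2}\le\alpha$. By Plancherel's formula, what remains is a Riemann sum in $k'$, the integrand of which is dominated by $\min\{(s+s')^{-2},|k|^{-4}\}$. Hence, uniformly in $x$, the covariance of $n_i^{-1/2}b_i^{1/4}\bar v_i$ converges to
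\begin{multline*}
\int_{\R^3}\frac{|k'|^4}{|k|^8}\,e^{-(s+s')\frac{|k'|^2}{|k|^4}}\frac{dk}{(2\pi)^3}
=\frac1{4\pi^2}\int_0^\pi\sin^5\vartheta\int_0^\infty e^{-(s+s')\xi^2\sin^2\vartheta}\,d\xi\,d\vartheta\\
=\frac{3}{64\sqrt{\pi(s+s')}},
\end{multline*}
where $\xi=1/|k|$. The covariances are dominated by $C(s+s')^{-1/2}$. The covariance operators on $L^2(0,1)$ thus converge weakly and their traces converge, which implies tightness in $L^2(0,1)$. Finally, each particle contributes at most $N^{-1/2}\|G_s\|_{L^\infty}\lesssim a^{1/2}\to0$ to the Poisson integral, so that all cumulants of order at least three vanish in the limit.

\step2 Proof of (ii).

We use the units associated with the horizon $T/\eta$, where $\eta>0$ is fixed so small that $\varphi_i:=\varphi(\sqrt{\eta b_i}\,\cdot)$ has spectrum in $\{|k|\le1\}$. All the moments of $\varphi_i$ vanish, so that $N^{1/2}\varphi_i*n=O(N^{1/2}H^{-m})$ is negligible. We therefore have to study
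$$
n_i^{-\frac12}(\eta b_i)^{\frac34}(\varphi_i*\rho(\eta))(x_i(\eta)),
$$
to which only a bounded number of scales $R\lesssim1$ contribute. For each of them we use \eqref{e.duhamel} at the single time $t=\eta$, with $\theta=\sqrt\e$ and with $\hat\psi_\tau$ replaced by $\hat\varphi_i\,p_1(Rk)e^{-\tau\Gamma}$. This kernel solves the same equation and satisfies Lemma~\ref{lem:kernel}(iii) for $\tau\lesssim1$. Since $(R^{-2}+\tau)^{-1}\lesssim1$, no integration in $t$ is needed to bound the right-hand side, which is $O(\sqrt\e+\sqrt\alpha)$ on average over $\calS_1$ because $X(2)\lesssim1$. At both endpoints, replacing $q$ by $f$ costs $O(\theta)$, by $|f-q|\le f^2/M$ and Corollary~\ref{cor:apriori}(ii). Hence
$$
(\varphi_i*\rho(\eta))(x_i(\eta))-(e^{-\eta b_i\Gamma}\varphi_i*\rho(0))(x_i(0))\to0\quad\text{in probability}.
$$
Up to the term $j=i$, which is $O(N^{-1/2})$, the second expression is a centered Poisson integral with jumps $O(N^{-1/2})$. We conclude as in Step~1. \qed

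\subsection{Proposition~\ref{prop:var}: Second moments}

The assumption reads $\e^2V\gamma^3\le1$. Let $1\le c\le2$, let $\iota=2\gamma^{-2}$, and let $\zeta(z)$ be a cut-off for $\calZ_c$ in $\calZ_{c+\gamma^{-2}}$ with $|\zeta'|\lesssim\gamma^2/H$. With $f=P_R\rho$ and $\rho^\flat=S_{1/4}\rho$, it follows from \eqref{e.rho} that $h:=\zeta f$ solves
$$
\partial_th+b\,\Gamma_Rh=e':=b[\Gamma_R,\zeta]f+\zeta[P_R,b]u_3-\e\zeta P_R\nabla\cdot(U\rho^\flat+S_{1/2}J).
$$
We test this equation with $h/b$. The multiplier $K_R:=p_1(Rk)\hat K$ satisfies $|K_R|^2\lesssim R^2\Gamma_R$, so that
$$
\Big(\int_0^1\|K_Rh\|_{L^2}^2dt\Big)^{\frac12}\lesssim R\|h(0)\|_{L^2}+R\int_0^1\|e'\|_{L^2(\operatorname{supp}\zeta)}dt.
$$
We have $\zeta P_Ru=K_Rh-[K_R,\zeta]f$ and $\E[\|h(0)\|_{L^2}^2]\lesssim R^{-3}V$.

Both $\Gamma_R$ and $K_R$ have the form \eqref{e.factor}, and $\nabla'$ commutes with $\zeta$. Moreover, the identity $\sigma(ak)k'\hat\rho=|k|^2(k_3\hat u'-k'\hat u_3)$ shows that $R^3\nabla'f$ is the convolution of $u$ with a normalized Schwartz kernel of scale $R$. On the support of $\zeta$, the three commutators above therefore have normalized $L^2$ norm $\lesssim\gamma^2\frac RH\|u\|_{2,c+\iota}$. For the fluxes, \eqref{e.band} and Corollary~\ref{cor:apriori} give
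$$
\|\rho^\flat\|_{L^\infty(\calZ_3)}\lesssim\|\rho^\flat\|_{L^2(\calZ_4)}\lesssim V^{\frac12},\qquad\int_0^1\|S_{1/2}J\|_{L^2(\calZ_3)}\lesssim\int_0^1\|S_{1/2}J\|_{L^1(\calZ_4)}\lesssim V.
$$
Altogether,
$$
\|P_Ru\|_{2,c}\lesssim R^{-\frac12}+(\gamma^2\alpha+\e V^{\frac12})(1+\|u\|_{2,c+\iota}).
$$
We sum over $R$ and add $\|u-U\|_2\lesssim1$. Since $\gamma(\gamma^2\alpha+\e V^{1/2})\to0$, we obtain $\|u\|_{2,c}\le C+\frac12\|u\|_{2,c+\iota}$. Iterating as in Section~\ref{sec:key} yields $\|u\|_{2,1}\lesssim1$, which is the claim in the rescaled units. \qed

\section{Proofs of the a priori estimates}\label{sec:apriori}

Below, $\int dk$ stands for $\Lambda^{-2}\sum_{k'\ne0}\int\frac{dk_3}{2\pi}$. The set $\{|k|\le\varrho\}$ has measure $\lesssim\varrho^3$ for all $\varrho>0$, and it is empty for $\varrho<2\pi/\Lambda$. Hence, for non-increasing $\Theta\ge0$,
\begin{equation}\label{e.count}
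\int\Theta(|k|)\,dk\lesssim\int_{\R^3}\Theta(|k|\vee\Lambda^{-1})\,dk.
\end{equation}

\subsection{Lemma~\ref{lem:diss}: Lower bound on the dissipation}

We decompose
$$
g=g\mathds1_{|x|\le r}+g_1+g_2,\qquad\hat g_1(k):=\frac{|k'|^2}{|k|^4(1+r^2|k|^2)^2},
$$
so that, with obvious notation, $D=F[\kappa_+]+F[wg_1]+F[wg_2]+F[w_\infty g]$. The first kernel is pointwise nonnegative, the second one is essentially positive definite, and the last two are small. We apply Lemma~\ref{lem:tail} with $y=2\lambda V$. In this proof $C$ does not depend on $r$ or $\lambda$, and $\beta$ is small depending on both.

\step1 The singular part.

By Lemma~\ref{lem:kernel}(i), $\kappa_+\ge0$, $\sup_x\int\kappa_+(x,\cdot)n\le Cr^2$, and $\|\kappa_+\|_\HS^2\le CrV$. By Lemma~\ref{lem:tail}(ii), outside a rare set,
$$
F[\kappa_+]\ge\max\{F[\kappa_+],0\}-C(r^2\lambda+r^{-1})V.
$$

\step2 The long-range part.

Set $\Psi:=\calA^{-1}Z$, so that $g_1*\rho=-\nabla'\cdot\Psi$. Restoring the diagonal and integrating by parts,
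$$
F[wg_1]+\frac{g_1(0)}N\sum_iw(z_i)=\int w\Psi\cdot\nabla'\rho=\int Z\cdot\calA(w\Psi)=\int w|Z|^2+\int Z\cdot[\calA,w]\Psi.
$$
Each derivative that falls on $w$ or $\sqrt w$ gains a factor $H^{-1}$. Since $\sqrt w\Psi$ has zero horizontal averages,
$$
\|\sqrt w\Psi\|_{H^4}\le C_r\Lambda^2\|\calA(\sqrt w\Psi)\|_{L^2}\le C_r\Lambda^2\big(\|\sqrt wZ\|_{L^2}+H^{-1}\|\sqrt w\Psi\|_{H^4}\big),
$$
and the last term can be absorbed by \eqref{e.hyp2}. The commutator term is thus at most $C_r\alpha\int w|Z|^2$. Next, $|g_1|\le C/r$ by \eqref{e.count}. Since $\int\exp(\sum_iw(z_i))d\pi\le e^{CNV}$, we have $\sum_iw(z_i)\le CNV$ outside a set of measure $e^{-NV}$. Hence, outside a rare set,
$$
F[wg_1]\ge\frac12\int w|Z|^2-Cr^{-1}V.
$$

\step3 The remainders and conclusion.

For $a\le r$ we have $|\hat g-\hat g_1|\le C\min\{r^2,|k|^{-2}\}$. With \eqref{e.count} and Lemma~\ref{lem:kernel}(i), this gives $|\hat g_2|\le Cr^2$, $\|g_2\|_{L^2}\le C$, and $|g_2|\le C/r$. As $y/N\le2\lambda\alpha\to0$, Lemma~\ref{lem:tail}(i) yields $|F[wg_2]|\le C(\lambda^{1/2}+r^2\lambda)V$ outside a rare set.

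Finally, $|\hat g|\le\Lambda^2$, $\|g\|_{L^2}^2\le C\Lambda$, $|g|\le C/a$, and $\int n\le C\beta^{-12}$. All four norms of the kernel $w_\infty(x)g(x-y)$ are therefore $O(\beta)$, and $|F[w_\infty g]|\le V$ outside a rare set. Altogether,
$$
D\ge\calD-C(r^2\lambda+\lambda^{\frac12}+r^{-1})V.
$$
It remains to choose first $r$ small, and then $\lambda$ large. \qed

\subsection{Proposition~\ref{prop:transfer}: Propagation of rare events}

\step1 Liouville's theorem.

Set $A_t:=\sum_i\big(\log n(z_i(t))-\log n(z_i(0))\big)$. Given the number of particles, the initial positions have density proportional to $\prod_in(z_i)$. The vector field $(v_i)_i$ is Lipschitz and divergence-free, so that its flow preserves the Lebesgue measure. For all measurable $\Phi\ge0$, this gives
\begin{equation}\label{e.liouville}
\E\big[e^{A_t}\Phi(\calP_t)\big]=\int\Phi\,d\pi.
\end{equation}
Since $n'/n=-(w+w_\infty)/H$ and $\e/H=N^{-1/2}$, we also have $\dot A_t=D(\calP_t)$.

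\step2 Bootstrap.

Let $t_*:=1\wedge\inf\{t:A_t\le-\lambda V\}$. By \eqref{e.liouville}, for any rare set $\calE$,
\begin{equation}\label{e.stopped}
\Pm[\calP_t\in\calE,\ t\le t_*]\le e^{\lambda V}\pi(\calE)\lesssim e^{-V},
\end{equation}
which is negligible because $V\ge\beta^{-\delta}$. We apply this to the exceptional set $\calE_0$ of Lemma~\ref{lem:diss}. The random variable $B:=\int_0^{t_*}(\mathds1_{\calE_0}(|D|+\calD))(\calP_t)\,dt$ is then negligible, and
$$
A_{t_*}\ge\int_0^{t_*}\calD(\calP_t)\,dt-\tfrac12\lambda V-B.
$$
If $t_*<1$, then $A_{t_*}=-\lambda V$, which forces $B\ge\frac12\lambda V$. The event $\{t_*<1\}$ is thus negligible, and the first claim follows from \eqref{e.stopped}. By \eqref{e.liouville} with $\Phi=1$, we have $\Pm[A_1\ge V]\le e^{-V}$. The last display then gives the second claim. \qed

\subsection{Corollary~\ref{cor:apriori}: Control of the small scales}

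By Proposition~\ref{prop:transfer}, it suffices to prove the statements at fixed time for all configurations outside a rare set.

\step1 Proof of (i) and (ii).

The number of points in a box $Q$ is a Poisson variable with mean $\mu_Q\lesssim N$. For $C$ large, it exceeds $CN$ with probability at most $(e\mu_Q/CN)^{CN}\le\mu_Qe^{-N}$. If $Q$ meets $\calZ_c$, it is below $N/C$ with probability at most $e^{-N/C}$. Since $\sum_Q\mu_Q\lesssim\beta^{-12}$ and $V\le\alpha N$, the union of these events is rare.

For (ii), set $\kappa(x,y):=\int_{\calZ_c}\phi_s(\xi-x)\phi_s(\xi-y)d\xi$, with $\phi_s$ periodized. Then
$$
\int_{\calZ_c}|\phi_s*\rho|^2=F[\kappa]+\frac1N\sum_i\kappa(x_i,x_i).
$$
The last term is $\lesssim s^{-3}V$ by (i). As $\|\kappa\|_\op\lesssim1$, $\|\kappa\|_\HS^2\lesssim s^{-3}V$, and $\|\kappa\|_{\infty,2}^2+\|\kappa\|_{L^\infty}\lesssim s^{-3}$, the same bound holds for $F[\kappa]$ by Lemma~\ref{lem:tail}(i).

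\step2 Proof of (iii).

Fix a Schwartz function $\phi\ge\mathds1_{|x|\le1}$ and set $\mu_s:=\phi_s*\frac1N\sum_i\delta_{x_i}=\phi_s*n+N^{-1/2}\phi_s*\rho$. Since $Na^3=1$, (ii) gives $\int_{\calZ_{c+1}}\mu_s^2\lesssim V$ for $a\le s\le1$. Let $s_0\in[a,2a)$ be dyadic, and write
$$
u-U=\sum_{s_0\le s\le1/2}P_su+(1-S_{s_0})u,
$$
where $s$ is dyadic. Each $s^j\nabla^jP_su$ is $s^2$ times a convolution of the type considered in (ii), so that its norm in $L^2(\calZ_{c+1})$ is $\lesssim(sV)^{1/2}$. By the embedding $W^{3,1}\subset L^\infty$ on balls of radius $s$ and by the Cauchy-Schwarz inequality,
$$
\frac1N\sum_{x_i\in\calZ_c}|P_su(x_i)|\lesssim\sum_{j=0}^3\int_{\calZ_{c+1}}\mu_s\,s^j|\nabla^jP_su|\lesssim s^{\frac12}V.
$$
Both bounds are summable over $s$. By Lemma~\ref{lem:kernel}(i),
$$
|(1-S_{s_0})u|\lesssim a^{\frac12}\big(a^{-3}\langle\tfrac\cdot a\rangle^{-m}\big)*\mu_a,
$$
and the right-hand side varies by a bounded factor on balls of radius $a$. The last piece thus obeys the same two bounds with $s=a$. We conclude by noting that $v_i^\sharp=(u-U)(x_i)-N^{-1/2}K(0)$, where $N^{-1/2}|K(0)|\lesssim a^{1/2}$.

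\step3 The first three terms in \eqref{e.apriori}.

By Proposition~\ref{prop:transfer}, $\int_0^1\int_{\calZ_{c+1}}|Z|^2\lesssim V$. The bound on $\nabla'P_R\rho=\calA P_RZ$ follows at once. Since $\hat K$ contains a factor $k'$, the field $\nabla U$ is the image of $Z$ by a bounded multiplier supported in $\{|k|\le2\}$. This multiplier can be cut off smoothly at $|k|\sim1/\Lambda$ without changing $\nabla U$, so that the part of $Z$ outside $\calZ_{c+1}$ is negligible, and Plancherel's formula gives the bound on $\nabla U$. The bound on $U$ is Poincar\'e's inequality in $x'$.

\step4 The flux.

Let $\phi$ now be the periodized kernel of $S_{1/2}$, and let $K^\sharp:=(1-S_1)K$. By the definition of $J$, and since $K^\sharp*n=0$,
$$
S_{1/2}J(\xi)=F[\kappa_\xi]-\frac{S_1K(0)}N\sum_i\phi(\xi-x_i),\qquad\kappa_\xi(x,y):=\phi(\xi-x)K^\sharp(x-y).
$$
The last term is bounded by (i). We treat the first one component by component. In each of the $O(V)$ boxes $Q$ that meet $\calZ_c$, pick a point $\xi_Q$ at a common relative position. Then
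$$
\sum_Q|F[\kappa_{\xi_Q}]|=\max F[\kappa],\qquad\kappa=\sum_Q\pm\kappa_{\xi_Q},
$$
where the maximum runs over at most $e^{CV}$ choices of signs. By Lemma~\ref{lem:kernel}(i), each of these kernels satisfies
$$
|\kappa(x,y)|\lesssim\langle\operatorname{dist}(x,\calZ_c)\rangle^{-m}\,(a+|x-y|)^{-1}\langle x-y\rangle^{-m}.
$$
Write $\kappa=\kappa'+\kappa''$, where $\kappa'$ is the restriction of $\kappa$ to $\{x\in\calZ_{c+1},\,|x-y|\le r\}$. We use Lemma~\ref{lem:tail} with $y=(2\lambda+C)V$, which leaves room for a union bound over the signs.

We have $\|\kappa''\|_\HS^2\lesssim V$, and the three other norms of $\kappa''$ are $\lesssim1$, whence $F[\kappa'']\lesssim V$. The symmetric part of $\kappa'$ is bounded in absolute value by $C_1\kappa_+$ for some $C_1\lesssim1$. Lemma~\ref{lem:tail}(ii) thus applies to the symmetric part of $C_1\kappa_+-\kappa'$, and it gives $F[\kappa']\le C_1F[\kappa_+]+CV$. Outside a rare set, we have proved
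$$
\sum_Q|F[\kappa_{\xi_Q}]|\lesssim\calD+V.
$$
We integrate over the relative position and over time, and apply Proposition~\ref{prop:transfer}. \qed

\subsection{Lemma~\ref{lem:slow}: Displacements}

A particle $i\in\mathcal I$ either stays in $\calZ_5$, or travels a distance at least $H$ inside $\calZ_5$. In both cases $d_i\wedge H\le\e\int_0^1|v_i|\mathds1_{x_i\in\calZ_5}dt$, and therefore
$$
(d_i\wedge H)^2\lesssim\int_0^1\big(\e^2|U(x_i)|^2+\e H|v_i^\sharp|\big)\mathds1_{x_i\in\calZ_5}\,dt.
$$
By Corollary~\ref{cor:apriori}, \eqref{e.sample}, and \eqref{e.band}, the left-hand side of \eqref{e.disp} is $\lesssim\e^2\Lambda^2+\e H$. By \eqref{e.hyp2}, this is $\lesssim\alpha H^2/\Lambda^2$. In particular, the expected number of particles of $\mathcal I$ that are not slow is $\lesssim\gamma^4\alpha\Lambda^{-2}NV$. Estimate \eqref{e.fast} then follows from the Cauchy-Schwarz inequality, \eqref{e.apriori}, and \eqref{e.lin}. \qed

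\section{Proofs of the other auxiliary results}\label{sec:aux}

\subsection{Lemma~\ref{lem:kernel}: Kernel estimates}

\step1 Proof of (i) and (ii).

Let $K^\circ$ be the kernel on $\R^3$ with the same symbol as $K$. It is given by $K^\circ=-\mathcal Me_3$, where, with $\hat x=x/|x|$, the Rotne-Prager-Yamakawa tensor is \cite{RP}
$$
\mathcal M(x)=\begin{cases}\frac1{8\pi|x|}\Big(\big(1+\frac{2a^2}{3|x|^2}\big)\mathrm{Id}+\big(1-\frac{2a^2}{|x|^2}\big)\hat x\otimes\hat x\Big),&|x|\ge2a,\\[1mm]
\frac1{6\pi a}\Big(\big(1-\frac{9|x|}{32a}\big)\mathrm{Id}+\frac{3|x|}{32a}\,\hat x\otimes\hat x\Big),&|x|\le2a.\end{cases}
$$
Hence $|K^\circ|\sim-K_3^\circ\sim(a+|x|)^{-1}$, and $|\nabla^jK^\circ|\lesssim|x|^{-1-j}$ for $|x|>2a$. The kernel of $S_s$ has unit mass and all its higher moments vanish. A Taylor expansion therefore gives the bound on $(1-S_s)K^\circ$, and $(1-S_s)K$ is its periodization. By \eqref{e.count}, $|S_1K|+|S_1K^\circ|\lesssim1$. It follows that $K=K^\circ+O(1)$ on $\{|x|\le\frac12\}$, which completes (i).

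For (ii), we combine \eqref{e.count} with the bounds $0\le\hat G_s\lesssim\min\{s^{-1},|k|^{-2},a^{-2}|k|^{-4}\}$ and $|\partial_{k_3}\hat G_s|\le|\partial_{k_3}\Gamma|\lesssim|k|^{-3}$.

\step2 Proof of (iii).

Set $\mu:=R_\tau/R$ and $\xi:=(R_\tau k',Rk_3)$, so that $Rk=(\xi'/\mu,\xi_3)$. On the support of $p_1(Rk)$ we have $\Gamma(k)=R^2\mu^{-2}|\xi'|^2\Theta(Rk)$, where $\Theta\sim1$ has bounded derivatives of all orders. Since $\tau R^2\mu^{-2}=1-\mu^{-2}$,
$$
(R^{-2}+\tau)\,\hat\psi_\tau(k)=|\xi'|^2\,(p_1\Theta)(\tfrac{\xi'}\mu,\xi_3)\,\exp\Big(-(1-\mu^{-2})|\xi'|^2\,\Theta(\tfrac{\xi'}\mu,\xi_3)\Big).
$$
As a function of $\xi$, the right-hand side is bounded in the Schwartz class, uniformly in $\mu\ge1$. Indeed, it has bounded support if $\mu\le2$, and it has bounded support in $\xi_3$ and Gaussian decay in $\xi'$ otherwise. The claim follows by Fourier inversion. \qed

\subsection{Lemma~\ref{lem:tail}: Tails of quadratic forms}

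Let $\nu:=Nn\,dx$, which is a finite measure.

\step1 Proof of (i).

We may assume that $\kappa$ is symmetric. Then $NF[\kappa]$ is the double Poisson integral of $\kappa$. With probability at least $1-Ce^{-y}$, the modulus of such an integral is bounded by a universal constant times
$$
\|\kappa\|_{L^2(\nu\otimes\nu)}\,y^{\frac12}+\|\kappa\|_{L^2(\nu)\to L^2(\nu)}\,y+\sup_x\|\kappa(x,\cdot)\|_{L^2(\nu)}\,y^{\frac32}+\|\kappa\|_{L^\infty}\,y^2.
$$
This is the Poisson form of the inequality of Gin\'e, Lata\l a, and Zinn \cite{GLZ}; see \cite{HRB} for processes on the line and \cite{AK} for general spaces. It remains to divide by $N$ and to use $n\lesssim1$.

\step2 Proof of (ii).

Set $\tilde\kappa:=\kappa/(8BN)$ and $\tilde F:=F[\kappa]/(8B)$, so that $\int\tilde\kappa(x,\cdot)d\nu\le\frac18$. By Markov's inequality, it suffices to show that
\begin{equation}\label{e.partition}
\log\int e^{-\tilde F}d\pi\le64\|\tilde\kappa\|_{L^2(\nu\otimes\nu)}^2=B^{-2}\|\kappa\|_\HS^2.
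\end{equation}
For $0\le s\le1$, let $\E_s$ be the expectation under the probability measure proportional to $e^{-s\tilde F}\pi$. It has all moments, because $\tilde F\ge-\frac14\sharp\calP$. Adding a point $x$ to the configuration increases $\tilde F$ by $2h(x)$, where
$$
h(x):=\sum_j\tilde\kappa(x,x_j)-\int\tilde\kappa(x,\cdot)\,d\nu\ge-\tfrac18.
$$
Hence $p(x):=e^{-2sh(x)}$ satisfies $p\le2$ and $|p-1|\le4|h|$. For the tilted measure, the Mecke formula becomes the Georgii-Nguyen-Zessin identity
\begin{equation}\label{e.gnz}
\E_s\Big[\sum_i\Phi(x_i,\calP\setminus\{x_i\})\Big]=\E_s\Big[\int\Phi(x,\calP)\,p(x)\,d\nu(x)\Big].
\end{equation}
Since $\tilde F=\sum_ih(x_i,\calP\setminus\{x_i\})-\int h\,d\nu$, it yields
\begin{equation}\label{e.deriv}
\frac d{ds}\log\int e^{-s\tilde F}d\pi=-\E_s[\tilde F]=\E_s\Big[\int h(1-p)\,d\nu\Big]\le4\int\E_s[h^2]\,d\nu.
\end{equation}
To estimate the right-hand side, set $\mathcal N(f):=\sum_if(x_i)-\int fp\,d\nu$ for bounded deterministic $f$. Adding a point $x$ multiplies $p(y)$ by $e^{-2s\tilde\kappa(x,y)}$. By \eqref{e.gnz} and Schur's test,
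\begin{align*}
\E_s[\mathcal N(f)^2]&=\E_s\Big[\int f(x)p(x)\Big(f(x)+\int f(y)p(y)\big(1-e^{-2s\tilde\kappa(x,y)}\big)d\nu(y)\Big)d\nu(x)\Big]\\
&\le3\|f\|_{L^2(\nu)}^2.
\end{align*}
Now $h(x)=\mathcal N(\tilde\kappa(x,\cdot))+\int\tilde\kappa(x,\cdot)(p-1)\,d\nu$, so that $\bar h:=\E_s[h^2]^{1/2}$ satisfies
$$
\bar h(x)\le2\|\tilde\kappa(x,\cdot)\|_{L^2(\nu)}+4\int\tilde\kappa(x,\cdot)\,\bar h\,d\nu.
$$
By Schur's test again, the last term has norm at most $\frac12\|\bar h\|_{L^2(\nu)}$ in $L^2(\nu)$. Hence $\|\bar h\|_{L^2(\nu)}\le4\|\tilde\kappa\|_{L^2(\nu\otimes\nu)}$. Inserting this into \eqref{e.deriv} and integrating over $s$ proves \eqref{e.partition}. \qed

\begin{thebibliography}{99}

\bibitem{AK}
R.~Adamczak and D.~Kutek.
Exponential inequalities and laws of the iterated logarithm for multiple Poisson--Wiener integrals and Poisson $U$-statistics.
arXiv:2408.04090.

\bibitem{BG}
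L.~Boccardo and T.~Gallou\"et.
Non-linear elliptic and parabolic equations involving measure data.
{\em J. Funct. Anal.}, 87:149--169, 1989.

\bibitem{CL}
R.~E. Caflisch and J.~H.~C. Luke.
Variance in the sedimentation speed of a suspension.
{\em Phys. Fluids}, 28:759--760, 1985.

\bibitem{DGL}
A.-L. Dalibard, J.~Guillod, and A.~Leblond.
Long-time behavior of the Stokes-transport system in a channel.
arXiv:2306.00780.

\bibitem{DL}
R.~J. DiPerna and P.-L. Lions.
Ordinary differential equations, transport theory and Sobolev spaces.
{\em Invent. Math.}, 98:511--547, 1989.

\bibitem{DG22}
M.~Duerinckx and A.~Gloria.
Sedimentation of random suspensions and the effect of hyperuniformity.
{\em Ann. PDE}, 8, 2022. arXiv:2004.03240.

\bibitem{DG26}
M.~Duerinckx and A.~Gloria.
Batchelor's formula and infrared renormalization for sedimentation.
arXiv:2607.09995.

\bibitem{DJ}
M.~Duerinckx and P.-E. Jabin.
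Singular mean-field limits for fluctuations around equilibrium.
arXiv:2605.28979.

\bibitem{ES}
D.~J. Evans and D.~J. Searles.
The fluctuation theorem.
{\em Adv. Phys.}, 51:1529--1585, 2002.

\bibitem{GLZ}
E.~Gin\'e, R.~Lata\l a, and J.~Zinn.
Exponential and moment inequalities for $U$-statistics.
In {\em High dimensional probability II}, Progr. Probab. 47, pages 13--38. Birkh\"auser, 2000.

\bibitem{G}
A.~Gloria.
A scalar version of the Caflisch-Luke paradox.
{\em Comm. Pure Appl. Math.}, 74, 2021.

\bibitem{GH}
\'E.~Guazzelli and J.~Hinch.
Fluctuations and instability in sedimentation.
{\em Annu. Rev. Fluid Mech.}, 43:97--116, 2011.

\bibitem{GPV}
M.~Z. Guo, G.~C. Papanicolaou, and S.~R.~S. Varadhan.
Nonlinear diffusion limit for a system with nearest neighbor interactions.
{\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{H}
R.~M. H\"ofer.
Sedimentation of inertialess particles in Stokes flows.
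{\em Comm. Math. Phys.}, 360:55--101, 2018.

\bibitem{HRB}
C.~Houdr\'e and P.~Reynaud-Bouret.
Exponential inequalities, with constants, for $U$-statistics of order two.
In {\em Stochastic inequalities and applications}, Progr. Probab. 56, pages 55--69. Birkh\"auser, 2003.

\bibitem{JW}
P.-E. Jabin and Z.~Wang.
Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels.
{\em Invent. Math.}, 214:523--591, 2018.

\bibitem{KS}
D.~L. Koch and E.~S.~G. Shaqfeh.
Screening in sedimenting suspensions.
{\em J. Fluid Mech.}, 224:275--303, 1991.

\bibitem{LP}
G.~Last and M.~Penrose.
{\em Lectures on the Poisson process}.
Cambridge University Press, 2018.

\bibitem{L}
J.~H.~C. Luke.
Decay of velocity fluctuations in a stably stratified suspension.
{\em Phys. Fluids}, 12:1619--1621, 2000.

\bibitem{M}
A.~Mecherbet.
Sedimentation of particles in Stokes flow.
{\em Kinet. Relat. Models}, 12:995--1044, 2019.

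\bibitem{M04}
P.~J. Mucha, S.-Y. Tee, D.~A. Weitz, B.~I. Shraiman, and M.~P. Brenner.
A model for velocity fluctuations in sedimentation.
{\em J. Fluid Mech.}, 501:71--104, 2004.

\bibitem{RP}
J.~Rotne and S.~Prager.
Variational treatment of hydrodynamic interaction in polymers.
{\em J. Chem. Phys.}, 50:4831--4837, 1969.

\bibitem{T07}
S.-Y. Tee, P.~J. Mucha, M.~P. Brenner, and D.~A. Weitz.
Velocity fluctuations of initially stratified sedimenting spheres.
{\em Phys. Fluids}, 19:113304, 2007.

\bibitem{T02}
S.-Y. Tee, P.~J. Mucha, L.~Cipelletti, S.~Manley, M.~P. Brenner, P.~N. Segr\`e, and D.~A. Weitz.
Nonuniversal velocity fluctuations of sedimenting particles.
{\em Phys. Rev. Lett.}, 89:054501, 2002.

\bibitem{Y}
H.~Yamakawa.
Transport properties of polymer chains in dilute solution: hydrodynamic interaction.
{\em J. Chem. Phys.}, 53:436--443, 1970.

\end{thebibliography}

\end{document}
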